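\documentclass[10pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\otp}{otp}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\CH}{\mathrm{CH}}

\newtheorem{theorem}{Theorem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{question*}{Question}
\begin{document}
\title{The filter extension property and generic absoluteness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that if every normal filter on $\kappa$ extends to a $\kappa$-complete ultrafilter, then forcing of size ${<}\kappa$ changes neither the theory of the Chang model nor, among models of $\CH$, the truth of $\Sigma^2_1$ statements. Woodin derived these conclusions from a Woodin limit of Woodin cardinals and from a measurable Woodin cardinal, respectively. In our setting there may be no Woodin cardinals at all.
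\end{abstract}
\maketitle

In \cite{Mitchell1979}, Mitchell asks how strong it is for a regular uncountable cardinal $\kappa$ to have the property that every $\kappa$-complete filter on $\kappa$ extends to a $\kappa$-complete ultrafilter. Gitik \cite{Gitik2020} calls such a cardinal \emph{$\kappa$-compact}, and obtains from it an inner model with a Woodin cardinal. Hayut shows that it is enough to extend the normal filters \cite{Hayut2020}, raises the lower bound to a non-domestic mouse using \cite{JSSS2009}, and conjectures that the exact strength is that of a cardinal $\delta$ which is $\delta^+$-$\Pi^1_1$-subcompact \cite{Hayut2019}. The gap is wide. Even for a strongly compact cardinal, the known lower bounds stop short of a Woodin limit of Woodin cardinals (see \cite{SargsyanTrang2024}). In this paper we show that a $\kappa$-compact cardinal nevertheless implies, outright, two generic absoluteness theorems whose usual hypotheses lie beyond these bounds.

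Recall that the \emph{Chang model} $C=L(\Ord^\omega)$ is the least inner model of $\mathrm{ZF}$ that contains every countable sequence of ordinals. A \emph{small extension} of $V$ is a generic extension by a poset in $V_\kappa$, possibly the trivial one. Let $T,T'$ be trees on $\omega\times\Ord$ whose projections are complementary in every small extension, so that $p[T]$ is ${<}\kappa$-universally Baire. A \emph{$\Sigma^2_1(T)$ statement} has the form
\[\exists B\subseteq\mathbb{R}\quad \langle H(\omega_1),\in,p[T],B\rangle\models\varphi(r),\]
where $\varphi$ is first order and $r$ is a real of $V$.

\begin{theorem*}
Let $\kappa$ be a regular uncountable cardinal such that every normal filter on $\kappa$ extends to a $\kappa$-complete ultrafilter.
\begin{enumerate}
\item In some generic extension there are a $V$-generic filter $K\subseteq\Col(\omega,{<}\kappa)$ and an elementary embedding of $C^V$ into $C^{V[K]}$. Consequently, the theory of $C$ with real parameters from $V$ is the same in all small extensions, and every set of reals in $C$ is Lebesgue measurable and has the Baire property.
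\item Let $T,T'$ be as above. If a $\Sigma^2_1(T)$ statement holds in some small extension, then it holds in every small extension that satisfies $\CH$.
\end{enumerate}
\end{theorem*}

Woodin proved (1) when $\kappa$ is a Woodin limit of Woodin cardinals and (2) when $\kappa$ is a measurable Woodin cardinal; see \cite[Sections 3.1 and 3.2]{Larson2004}, and \cite{ShelahWoodin1990} for the earlier results on $L(\mathbb{R})$. As far as we know, both parts are new even for a strongly compact $\kappa$. By Magidor \cite{Magidor1976}, such a $\kappa$ can be the only measurable cardinal, and then there are no Woodin cardinals in $V$ to which Woodin's theorems could be applied. We stress that the theorem does not decide Hayut's conjecture and does not produce a new inner model. For a $\kappa$ which is also Woodin, the conjectured lower bound follows from \cite{NeemanSteel2016} under an iterability hypothesis.

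The proof uses Woodin's stationary tower and the antichain catching method of \cite{FMS1988}. Its first step is a local form of Shelah's argument that strong compactness yields semistationary reflection (\cite[Chapter XIII]{Shelah1998}, see also \cite{Sakai2008}). The main point is that antichain catching at $\kappa$ has a consequence which passes to the ultrapower by a normal measure. This gives many cardinals below $\kappa$ that can take over the role of the Woodin cardinals, although they need not be measurable. For (2) we stretch a countable model until it has absorbed all the reals. This plan is taken from the known proofs of $\Sigma^2_1$-absoluteness (see \cite{FKLM2008}), but we use end extensions of elementary submodels in place of iteration trees.

From now on $\kappa$ is as in the theorem. In particular, it is measurable. We will use the hypothesis in the following form.

\begin{fact}[\cite{Hayut2020} and \cite{Hayut2019}]\label{fact: compactness}
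$\kappa$ is $\kappa$-compact. Equivalently, an $\mathcal{L}_{\kappa,\kappa}$-theory in a language of size $2^\kappa$ has a model whenever all of its subsets of size ${<}\kappa$ have models.
\end{fact}

Let $[X]^\omega$ denote the set of countable subsets of $X$. A set $S\subseteq[X]^\omega$ is \emph{stationary} if for every $F\colon X^{<\omega}\to X$, some member of $S$ is closed under $F$. We use Fodor's lemma freely, as well as the fact that lifts and projections of stationary sets are stationary. Write
\[X\sqsubseteq_\gamma Y\quad\text{if}\quad X\subseteq Y\ \text{ and }\ X\cap V_\gamma=Y\cap V_\gamma.\]

\begin{lemma}\label{lemma: reflection}
Let $\omega<\gamma<\kappa$ and let $S\subseteq[V_{\kappa+1}]^\omega$ be stationary. There is a set $w$ with $V_\gamma\subseteq w\subseteq V_{\kappa+1}$ and $|w|<\kappa$ such that
\[S_w=\{Y\in[w]^\omega\mid \exists Z\in S,\ Z\sqsubseteq_\gamma Y\}\]
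is stationary in $[w]^\omega$.
\end{lemma}
\begin{proof}
Suppose not. For each such $w$, choose $F_w\colon w^{<\omega}\to w$ under which no member of $S_w$ is closed. Let $\langle t_n\mid n<\omega\rangle$ list the terms in a language with one function symbol of each arity, and let $t_n^w$ be the interpretation of $t_n$ given by $F_w$. For $s\in w^{<\omega}$, let $c_w(n,s)=t^w_n(s)$ if this value is defined and lies in $V_\gamma$. Otherwise let $c_w(n,s)=\emptyset$.

We claim that there is $c\colon\omega\times V_{\kappa+1}^{<\omega}\to V_\gamma$ such that for every countable $Z\subseteq V_{\kappa+1}$ there is $w\supseteq Z$ for which $c$ and $c_w$ agree on $\omega\times Z^{<\omega}$. Take a propositional variable for each assertion ``$c(n,s)=v$''. There are $2^\kappa$ of them. The requirement that $c(n,s)$ has exactly one value is a sentence of $\mathcal{L}_{\kappa,\kappa}$. So is the requirement for a given $Z$, since there are fewer than $\kappa$ functions from $\omega\times Z^{<\omega}$ to $V_\gamma$. Any ${<}\kappa$ of these sentences are satisfied by $c_w$ for a large enough $w$. Thus $c$ exists, by Fact \ref{fact: compactness}.

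Pick $Z\in S$ which is closed under $c$, and let $w$ be as in the claim. Let $Y$ be the closure of $Z$ under $F_w$. Every element of $Y\cap V_\gamma$ is of the form $c_w(n,s)=c(n,s)$ with $s\in Z^{<\omega}$, so it belongs to $Z$. Hence $Z\sqsubseteq_\gamma Y$ and $Y\in S_w$, contradicting the choice of $F_w$.
\end{proof}

Next we recall the countable stationary tower.

\begin{definition}
Let $\alpha$ be inaccessible. A condition in $\Q_{<\alpha}$ is a stationary set $a\subseteq[V_\gamma]^\omega$, where $\omega<\gamma<\alpha$. We write $\gamma=\gamma(a)$. A countable set $X$ \emph{satisfies} $a$ if $X\cap V_{\gamma(a)}\in a$. We let $a\leq b$ if $\gamma(a)\geq\gamma(b)$ and every member of $a$ satisfies $b$. The set $X$ \emph{captures} $D\subseteq\Q_{<\alpha}$ if it satisfies some $d\in D\cap X$.
\end{definition}

Two conditions are compatible if and only if stationarily many sets satisfy both. In particular, compatibility does not depend on $\alpha$.

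Let $\theta>2^\kappa$ be regular. Following the terminology of \cite{CoxZeman2014}, a countable $Y\prec H(\theta)$ with $\kappa\in Y$ is \emph{self-generic} if it captures every predense $D\subseteq\Q_{<\kappa}$ that belongs to $Y$. Note that if $a\in Y$ is a subset of $[V_\gamma]^\omega$ and $Y\cap V_\gamma\in a$, then $a$ is stationary. It follows that
\[g_Y=\{a\in\Q_{<\kappa}\cap Y\mid Y\text{ satisfies }a\}\]
is a filter on $\Q_{<\kappa}\cap Y$. If $Y$ is self-generic, then the image of $g_Y$ is generic over the transitive collapse of $Y$.

\begin{lemma}\label{lemma: self-generic}
Let $X\prec H(\theta)$ be countable, $\kappa\in X$ and $\gamma\in X\cap\kappa$. There is a self-generic $Y\prec H(\theta)$ such that $X\sqsubseteq_\gamma Y$.
\end{lemma}
\begin{proof}
We may assume that $\gamma>\omega$. Let us first capture a single predense set $D\in X$. Let $S$ be the set of all $Z\in[V_{\kappa+1}]^\omega$ for which there is no countable $Z'\prec V_{\kappa+1}$ that captures $D$ and has $Z\sqsubseteq_\gamma Z'$.

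Suppose that $S$ is stationary, and let $w$ be as in Lemma \ref{lemma: reflection}. Fix an injection $e\colon w\to V_\eta$, where $\omega<\eta<\kappa$. Then
\[a=\{Z\in[V_\eta]^\omega\mid e^{-1}[Z]\in S_w\}\]
is a condition, so it is compatible with some $d\in D$. Hence there is a countable $Y\prec H(\theta)$ that contains $\kappa,e,d$ and satisfies both $a$ and $d$. Now $Y\cap w=e^{-1}[Y\cap V_\eta]\in S_w$, so there is $Z\in S$ with $Z\sqsubseteq_\gamma Y\cap w$. Since $V_\gamma\subseteq w$, we get $Z\sqsubseteq_\gamma Y\cap V_{\kappa+1}$. But $Y\cap V_{\kappa+1}$ is elementary in $V_{\kappa+1}$ and captures $D$, which contradicts $Z\in S$.

Thus $S$ is nonstationary. Since $S\in X$, we have $X\cap V_{\kappa+1}\notin S$. Let $Z'$ witness this, and put
\[X'=\{f(y)\mid f\in X\text{ is a function on }V_\kappa,\ y\in Z'\cap V_\kappa\}.\]
By the Tarski--Vaught test, $X\subseteq X'\prec H(\theta)$. Every function from $V_\kappa$ to $V_\kappa$ that lies in $X$ also lies in $Z'$, so $X'\cap V_\kappa=Z'\cap V_\kappa$. Therefore $X\sqsubseteq_\gamma X'$ and $X'$ captures $D$.

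Now build a chain $X=X_0\sqsubseteq_{\gamma_0}X_1\sqsubseteq_{\gamma_1}\cdots$ with $\gamma_0=\gamma$. At step $n$, arrange that $X_{n+1}$ captures a predense set $D_n\in X_n$, by a condition $d_n$, and let $\gamma_{n+1}=\max\{\gamma_n,\gamma(d_n)\}$. Choose the sets $D_n$ so that they list all the predense sets in $Y=\bigcup_n X_n$. Since $X_{n+1}\sqsubseteq_{\gamma_{n+1}}Y$, the model $Y$ still satisfies $d_n$. So $Y$ is as required.
\end{proof}

Lemma \ref{lemma: self-generic} speaks about all elementary submodels, and we see no reason for it to hold at smaller cardinals. The following consequence of it does reflect.

\begin{definition}
For an inaccessible $\alpha$, let $s_\alpha$ be the set of all $Z\in[V_{\alpha+1}]^\omega$ that capture every predense $D\subseteq\Q_{<\alpha}$ with $D\in Z$. For $a\in\Q_{<\alpha}$, let $a\wedge s_\alpha$ be the set of members of $s_\alpha$ that satisfy $a$. We say that $\alpha$ is \emph{good} if $a\wedge s_\alpha$ is stationary for every $a\in\Q_{<\alpha}$.
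\end{definition}

\begin{lemma}\label{lemma: good}
\begin{enumerate}
\item The set of good cardinals below $\kappa$ belongs to every normal measure on $\kappa$.
\item If $\alpha<\kappa$ is good, then $a\mapsto a\wedge s_\alpha$ is a complete embedding of $\Q_{<\alpha}$ into the part of $\Q_{<\kappa}$ below $s_\alpha$. In particular, $s_\alpha$ forces that $\dot G\cap\Q_{<\alpha}$ is $V$-generic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) First, $\kappa$ is good. Given $a\in\Q_{<\kappa}$ and $F\colon V_{\kappa+1}^{<\omega}\to V_{\kappa+1}$, take a countable $X\prec H(\theta)$ that contains $\kappa,a,F$ and satisfies $a$. Let $Y$ be self-generic with $X\sqsubseteq_{\gamma(a)}Y$. Then $Y\cap V_{\kappa+1}$ belongs to $a\wedge s_\kappa$ and is closed under $F$.

Let $M$ be the ultrapower of $V$ by a normal measure on $\kappa$. It contains $V_{\kappa+1}$ and all of its countable subsets, so it computes the sets $a\wedge s_\kappa$ correctly. These sets are stationary in $V$, and hence in $M\subseteq V$. So $\kappa$ is good in $M$, and (1) follows.

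(2) Since $\alpha$ is good, $a\wedge s_\alpha$ is a condition for every $a\in\Q_{<\alpha}$. The map clearly preserves order and incompatibility. Let $D\subseteq\Q_{<\alpha}$ be predense and let $b\leq s_\alpha$. Every $Z\in b$ with $D\in Z$ satisfies some $d\in D\cap Z$. By Fodor's lemma, a single $d$ works for a stationary set $b'\subseteq b$. Then $b'\leq b$ and $b'\leq d\wedge s_\alpha$.
\end{proof}

Let $G\subseteq\Q_{<\kappa}$ be $V$-generic. For each $\gamma$, the filter $G$ induces an ultrafilter on the subsets of $[V_\gamma]^\omega$ in $V$, which is fine and $V$-normal. The \emph{generic ultrapower} $j\colon V\to N$ is the direct limit of the ultrapowers by these ultrafilters. It is an $\omega$-model in which the identity function on $[V_\gamma]^\omega$ represents $j[V_\gamma]$ (see \cite[Chapter 2]{Larson2004}). Since this set is countable in $N$, every $V_\gamma$ with $\gamma<\kappa$ is countable in $V[G]$.

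\begin{lemma}\label{lemma: ultrapower}
Let $G\subseteq\Q_{<\kappa}$ be $V$-generic and let $j\colon V\to N$ be the generic ultrapower.
\begin{enumerate}
\item Every countable sequence of ordinals in $V[G]$ belongs to $V[G\cap\Q_{<\alpha}]$, for some good $\alpha<\kappa$ with $s_\alpha\in G$.
\item $N$ is well founded, and it is closed under countable sequences in $V[G]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a$ be a condition and let $\langle A_n\mid n<\omega\rangle$ be a sequence of maximal antichains. There is a club of $\alpha<\kappa$ such that each condition in $V_\alpha$ is compatible with a member of $A_n\cap V_\alpha$, for every $n$. By Lemma \ref{lemma: good}, this club contains a good $\alpha>\gamma(a)$. Put $b=a\wedge s_\alpha$. Then $b\leq a$, and $b$ forces that $\dot G\cap\Q_{<\alpha}$ is generic and meets every $A_n$. Taking for $A_n$ an antichain that decides the $n$-th term of a given sequence of ordinals, we obtain (1).

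For (2), let $\dot x_n$ be names for elements of $N$. Choose $A_n$ so that for each $d\in A_n$ there is a function $f^n_d$ on $[V_{\gamma(d)}]^\omega$ with $d\Vdash\dot x_n=[f^n_d]$. Let $\alpha$ and $b$ be as above. If $Z\in b$ contains all the sets $A_n\cap V_\alpha$, pick $d_n(Z)\in A_n\cap Z$ which is satisfied by $Z$, and define
\[f(Z)=\langle f^n_{d_n(Z)}(Z\cap V_{\gamma(d_n(Z))})\mid n<\omega\rangle.\]
Suppose that $b\in G$. By normality, $d_n(Z)$ is constant for $G$-almost every $Z$. Its constant value belongs to $G$, so it is the unique member of $A_n\cap G$. Hence the $n$-th term of $[f]$ is $\dot x_n^G$. By density, $N$ is closed under countable sequences. An infinite descending sequence would therefore belong to $N$, which is impossible.
\end{proof}

We will need to apply these lemmas in small extensions as well.

\begin{lemma}\label{lemma: small}
$\kappa$ is $\kappa$-compact in every small extension.
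\end{lemma}
\begin{proof}
Let $\mathbb{P}\in V_\kappa$ force that $\dot{\mathcal{F}}$ is a $\kappa$-complete filter on $\kappa$. Let $I$ be a set of $\kappa$ many names for ordinals below $\kappa$, such that every name for an ordinal below $\kappa$ is forced to be equal to a member of $I$. For each $\dot A$ with $\Vdash\dot A\in\dot{\mathcal{F}}$, consider the set $\{\dot\xi\in I\mid\ \Vdash\dot\xi\in\dot A\}$. By the maximality principle, any ${<}\kappa$ of these sets have a common element. So they all belong to a $\kappa$-complete ultrafilter $\mathcal{U}$ on $I$. If $g\subseteq\mathbb{P}$ is generic, then $\mathcal{U}$ generates a $\kappa$-complete ultrafilter in $V[g]$, by the L\'evy--Solovay theorem. Its image under $\dot\xi\mapsto\dot\xi^g$ extends $\dot{\mathcal{F}}^g$.
\end{proof}

It remains to recall two standard facts about forcing (see \cite[Chapters 15 and 26]{Jech2003}).

\begin{fact}\label{fact: intermediate}
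If $M\subseteq M[h]\subseteq M[k]$, where $h$ and $k$ are $M$-generic and $k$ is generic for a complete Boolean algebra $\mathbb{B}$, then $M[k]$ is a generic extension of $M[h]$ by a poset of size at most $|\mathbb{B}|$.
\end{fact}

\begin{fact}\label{fact: absorption}
Let $k$ be $M$-generic for a poset of size at most $\lambda$ in $M$, where $\lambda$ is infinite, and let $\mathbb{S}\in M$ force that $\mathcal{P}(\lambda)^M$ is countable. If $M[k]$ contains only countably many subsets of $\mathbb{S}$, then there is an $M$-generic $k'\subseteq\mathbb{S}$ with $k\in M[k']$.
\end{fact}

Indeed, such an $\mathbb{S}$ adds a generic for $\Col(\omega,\lambda)$. By homogeneity, $\Col(\omega,\lambda)$ embeds completely into the completion of $\mathbb{S}$, and hence so does the poset of $k$. It is then enough to choose a generic for the quotient.

\begin{proof}[Proof of the main theorem]
Let us prove (1). Let $G$ and $j\colon V\to N$ be as in Lemma \ref{lemma: ultrapower}. Then $C^N=C^{V[G]}$, so $j$ embeds $C^V$ elementarily into $C^{V[G]}$.

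In $V[G]$, consider the set of all $V$-generic filters $k\subseteq\Col(\omega,{<}\alpha)$ with $\alpha<\kappa$, ordered by inclusion. Force with it, and let $K$ be the union of the generic set. Suppose that $k$ is a condition and that $s\in V[G]$ is a countable sequence of ordinals. As $k$ is countable in $V[G]$, Lemma \ref{lemma: ultrapower} shows that $k$ and $s$ lie in a common small extension of $V$ inside $V[G]$. By Facts \ref{fact: intermediate} and \ref{fact: absorption}, $k$ has arbitrarily long extensions $k'$ with $s\in V[k']$. Since $\Col(\omega,{<}\kappa)$ is $\kappa$-c.c., it follows that $K$ is $V$-generic for $\Col(\omega,{<}\kappa)$, and that $V[K]$ and $V[G]$ have the same countable sequences of ordinals. Hence $C^{V[K]}=C^{V[G]}$, and we have the required embedding.

By homogeneity, for a real $r$ we have $C\models\varphi(r)$ if and only if $\Col(\omega,{<}\kappa)$ forces that $C\models\varphi(r)$. By Lemma \ref{lemma: small}, the same is true in every small extension $V[g]$. A $\Col(\omega,{<}\kappa)$-extension of $V[g]$ is also one of $V$, so the theories agree. Finally, by \cite{Solovay1970}, $C^{V[K]}$ satisfies that every set of reals is Lebesgue measurable and has the Baire property. Therefore so does $C^V$, and it contains all the Borel codes of $V$.

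\medskip

We turn to (2). Let $\Phi$ be a $\Sigma^2_1(T)$ statement with real parameter $r$, and let $\mathbb{P}\in V_\kappa$ force $\Phi$. Let $W=V[g]$ satisfy $\CH$, where $g\subseteq\mathbb{P}_0\in V_\kappa$ is generic. We must show that $W\models\Phi$.

In $V$, fix a normal measure $U$ on $\kappa$. Fix also a rank initial segment $\mathcal{M}$ of $V$ that contains $U,T,T'$ and is $\Sigma_n$-elementary in $V$, where $n$ is large enough for the lemmas and facts above to hold in it. By Lemmas \ref{lemma: good} and \ref{lemma: small} and the L\'evy--Solovay theorem,
\[E=\{\alpha<\kappa\mid\ \Vdash_{\mathbb{P}}\alpha\text{ is good}\}\in U.\]

From now on we work in $W$, where $\kappa$ is $\kappa$-compact and $U$ generates a normal measure. Let $\langle x_\zeta\mid\zeta<\omega_1\rangle$ enumerate the reals, and let $\theta>|\mathcal{M}|$ be regular. Call a countable $X\prec H(\theta)$ \emph{suitable} if it contains all the objects that we have fixed. Let $M_X$ and $\kappa_X$ be the images of $\mathcal{M}$ and $\kappa$ under the transitive collapse of $X$. The images of other objects are marked with a bar. An inclusion $X\subseteq Y$ induces an elementary embedding of $M_X$ into $M_Y$. If $X\sqsubseteq_\gamma Y$ and $\gamma\in X\cap\kappa$, then these two models have the same $V_{\bar\gamma}$, and the embedding is the identity on it.

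For a suitable $X$, define
\[\xi(X)=\min\bigcap(U\cap X),\qquad X^+=\{f(\xi(X))\mid f\in X\text{ is a function on }\kappa\}.\]
Then $X^+$ is suitable and $\xi(X)\in E$. By normality, $X^+\cap V_{\xi(X)}=X\cap V_\kappa$. So $X\sqsubseteq_\gamma X^+$ for every $\gamma\in X\cap\kappa$, and $\xi(X)$ collapses to $\kappa_X$. By the L\'evy--Solovay theorem, $M_{X^+}$ is the ultrapower of $M_X$ by $\bar U$. In particular, the induced embedding has critical point $\kappa_X$, and the two models have the same $V_{\kappa_X+1}$.

\begin{claim}\label{claim: generic}
Let $X$ be suitable, let $\gamma\in X\cap\kappa$, and let $z$ be a real. There is a suitable $Y$ with $X\sqsubseteq_\gamma Y$ such that $z$ belongs to a generic extension of $M_Y$ by a poset of rank less than $\kappa_Y$.
\end{claim}
\begin{proof}
Say $z=x_\zeta$. Apply the operation $X\mapsto X^+$ countably many times, taking unions at limit stages. Each step adds a new ordinal below $\kappa$ on top of the previous ones. So we obtain a suitable $X'$ with $X\sqsubseteq_\gamma X'$, and an ordinal $\eta\in X'\cap\kappa$ above $\gamma$ with $\otp(X'\cap\eta)>\zeta$. By Lemma \ref{lemma: self-generic}, applied in $W$, there is a self-generic $Y'$ with $X'\sqsubseteq_\eta Y'$.

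Let $f\in Y'$ assign to each $Z\in[V_\eta]^\omega$ a subset of $\omega$ that codes the sequence $\langle x_\nu\mid\nu<\otp(Z\cap\eta)\rangle$. Put $a_m=\{Z\in[V_\eta]^\omega\mid m\in f(Z)\}$. Then
\[m\in f(Y'\cap V_\eta)\iff a_m\in g_{Y'},\]
and $z$ can be read off $f(Y'\cap V_\eta)$. Hence $z\in M_{Y'}[\bar g][\bar g_{Y'}]$, where $\bar g_{Y'}$ is the pointwise image of $g_{Y'}$. This is a generic extension of $M_{Y'}$ by a poset that may be taken to be a subset of $V_{\kappa_{Y'}}$.

Let $Y=(Y')^+$. Since $M_Y$ and $M_{Y'}$ have the same $V_{\kappa_{Y'}+1}$, the filter is generic over $M_Y$ as well, and $z$ has a name in $M_Y$. As $\kappa_{Y'}<\kappa_Y$, the claim follows.
\end{proof}

Fix a suitable $X_0$ and an $M_{X_0}$-generic filter $h\subseteq\bar{\mathbb{P}}$. We will build a continuous increasing chain $\langle X_\alpha\mid\alpha\leq\omega_1\rangle$, in which $X_\alpha$ is suitable for $\alpha<\omega_1$. Write $M_\alpha$, $\kappa_\alpha$ and $\xi_\alpha$ for $M_{X_\alpha}$, $\kappa_{X_\alpha}$ and $\xi(X_\alpha)$. We require that
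\begin{equation}\label{eq: chain}\tag{$*$}
X_\alpha^+\sqsubseteq_{\xi_\alpha+1}X_\beta\quad\text{for all }\alpha<\beta.
\end{equation}
This implies that the embedding $i_{\alpha\beta}\colon M_\alpha\to M_\beta$ has critical point $\kappa_\alpha$, and that the two models have the same $V_{\kappa_\alpha+1}$. So $h$ is generic over every $M_\alpha$, and $i_{\alpha\beta}$ lifts to an embedding of $M_\alpha[h]$ into $M_\beta[h]$. Let $\Q_\alpha$ be the tower $\Q_{<\kappa_\alpha}$ of $M_\alpha[h]$. For $\beta>\alpha$ it is also the tower $\Q_{<\kappa_\alpha}$ of $M_\beta[h]$, and it has the same dense subsets in both models.

\begin{claim}\label{claim: chain}
There are a chain as above and an increasing sequence $\langle H_\alpha\mid\alpha\leq\omega_1\rangle$ such that $H_\alpha\subseteq\Q_\alpha$ is generic over $M_\alpha[h]$ for every $\alpha\leq\omega_1$, and $x_\alpha\in M_{\alpha+1}[h][H_{\alpha+1}]$ for every $\alpha<\omega_1$.
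\end{claim}
\begin{proof}
Let $H_0$ be any generic filter for $\Q_0$. At a limit stage $\beta\leq\omega_1$, take unions. Then $M_\beta[h]$ is the direct limit of the previous models, and $\Q_\beta=\bigcup_{\alpha<\beta}\Q_\alpha$. A dense set $D\in M_\beta[h]$ is of the form $i_{\alpha\beta}(D')$ for some $\alpha<\beta$. We have $D'\subseteq D$, and $H_\alpha$ meets $D'$. So $H_\beta$ is generic.

Suppose that $X_\alpha$ and $H_\alpha$ are given. Let $z$ be a real that codes the hereditarily countable set $\langle h,H_\alpha,x_\alpha\rangle$. Apply Claim \ref{claim: generic} to $X_\alpha^+$, $\xi_\alpha+1$ and $z$, and let $X_{\alpha+1}$ be the resulting model. This preserves \eqref{eq: chain}. Let $k$ be $M_{\alpha+1}$-generic for a poset of rank less than $\kappa_{\alpha+1}$, with $z\in M_{\alpha+1}[k]$. The filter $H_\alpha$ is generic over $M_{\alpha+1}[h]$, and
\[M':=M_{\alpha+1}[h][H_\alpha]\subseteq M_{\alpha+1}[k].\]
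By Fact \ref{fact: intermediate}, $M_{\alpha+1}[k]$ is a generic extension of $M'$ by a poset of size less than $\kappa_{\alpha+1}$, and it contains $x_\alpha$.

Since $\xi_\alpha\in E$, the cardinal $\kappa_\alpha$ is good in $M_{\alpha+1}[h]$. By Lemma \ref{lemma: good} applied there, $\Q_\alpha$ embeds completely into the part of $\Q_{\alpha+1}$ below $s_{\kappa_\alpha}$. Let $\mathbb{S}\in M'$ be the quotient by $H_\alpha$. It forces that every ordinal below $\kappa_{\alpha+1}$ is countable, and $\kappa_{\alpha+1}$ is inaccessible in $M'$. All these models are countable. So by Fact \ref{fact: absorption}, there is an $M'$-generic filter for $\mathbb{S}$ whose extension contains $x_\alpha$. It corresponds to a filter $H_{\alpha+1}\subseteq\Q_{\alpha+1}$ which is generic over $M_{\alpha+1}[h]$ and contains $H_\alpha$, as required.
\end{proof}

Let $M=M_{\omega_1}$ and $H=H_{\omega_1}$. For each $\alpha<\omega_1$, the embedding $i_{\alpha+1,\omega_1}$ fixes $H_{\alpha+1}\subseteq H$ pointwise, so it lifts to an embedding of $M_{\alpha+1}[h][H_{\alpha+1}]$ into $M[h][H]$. Hence $x_\alpha\in M[h][H]$. We conclude that $M[h][H]$ contains all the reals of $W$.

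Let $j\colon M[h]\to N$ be the generic ultrapower given by $H$. By Lemmas \ref{lemma: small} and \ref{lemma: ultrapower}, applied inside $M[h]$, we may take $N$ to be transitive, and it contains all the reals of $W$. By the choice of $\mathbb{P}$, the model $M[h]$ satisfies $\Phi$ with $\bar T$ in place of $T$. Therefore $N$ satisfies $\Phi$ with $j(\bar T)$ in place of $T$.

Let us check that $p[j(\bar T)]^N=p[T]^W$. By Lemma \ref{lemma: ultrapower}, every real $x$ lies in a small extension of $M$. So $x\in p[\bar T]$ or $x\in p[\bar T']$. In the first case $x\in p[T]$, since $\bar T$ embeds into $T$. Also $x\in p[j(\bar T)]$, and this holds in $N$ by the absoluteness of well-foundedness. In the second case, the same argument shows that $x\in p[T']$ in $W$ and $x\in p[j(\bar T')]$ in $N$. So $x$ belongs to neither $p[T]^W$ nor $p[j(\bar T)]^N$.

Thus $N$ and $W$ have the same $H(\omega_1)$ and interpret the predicate in the same way. A set $B\in N$ that witnesses $\Phi$ in $N$ therefore witnesses it in $W$.
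\end{proof}

Note that if there is a proper class of cardinals $\kappa$ which are $\kappa$-compact, then the theorem applies to all set forcing. In particular, a proper class of strongly compact cardinals implies that the theory of the Chang model is generically invariant, and that all set generic extensions satisfying $\CH$ agree on $\Sigma^2_1$ statements with universally Baire parameters.

The proof used only that $\kappa$ is measurable and that Lemma \ref{lemma: self-generic} holds in every small extension. A measurable Woodin cardinal has these properties too, so the argument treats Woodin's hypothesis and the filter extension property in the same way. On the other hand, it produces no extenders below $\kappa$, and we do not know how to convert the good cardinals into Woodin cardinals of an inner model. This leaves the following test case for Hayut's conjecture.

\begin{question*}
If $\kappa$ is $\kappa$-compact, is there an inner model with a measurable Woodin cardinal?
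\end{question*}

\end{document}
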